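\documentclass[letterpaper,12pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Fl}{\mathcal{F}\ell}
\newcommand{\Poly}{\mathtt{Poly}}
\newcommand{\Cone}{\mathtt{Cone}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\bw}{{\textstyle\bigwedge}}
\DeclareMathOperator{\hilb}{\mathtt{hilb}}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\newcommand{\newword}[1]{\textbf{\emph{#1}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{introg}{Theorem \ref{thm:g}}
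\newtheorem*{introsigns}{Theorem \ref{thm:signs}}
\newtheorem*{introf}{Corollary \ref{cor:fvector}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{$K$-classes for matroids and the $f$-vector conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fink and Speyer attach to each matroid a $K$-class on the Grassmannian, from which they
extract the Tutte polynomial and Speyer's $g$-polynomial.
We prove that the $g$-polynomial of every matroid has nonnegative coefficients, as Speyer conjectured,
and that it has no internal zeros.
The tropical $f$-vector conjecture follows.
We also determine the signs in the Fink--Speyer construction for every negative twist of the class.
\end{abstract}

\section{Introduction}\label{sec:intro}

A $d$-dimensional subspace of $\CC^n$ determines a torus orbit closure in the Grassmannian $G(d,n)$,
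and vanishing theorems force many invariants of this variety to have a definite sign.
Most matroids do not come from a subspace.
Nevertheless, Fink and Speyer \cite{FS}, continuing \cite{KT1}, construct for each rank $d$ matroid $M$ on $n$ elements
a class $y(M)\in K^0(G(d,n))$ which stands in for the structure sheaf of the orbit closure.
In this paper we show that the signs predicted for their invariants persist when no variety is present.

We recall the two main theorems of \cite{FS}. Consider the maps
\[
G(d,n)\xleftarrow{\ \pi_d\ }\Fl(1,d,n-1;n)\xrightarrow{\ \pi_{1(n-1)}\ }\PP^{n-1}\times\PP^{n-1},
\]
and let $\alpha$ and $\beta$ be the $K$-classes of hyperplanes in the two factors on the right.
The first theorem identifies $(\pi_{1(n-1)})_*\pi_d^*(y(M)[\OO(1)])$ with the Tutte polynomial of $M$.
The second says that, if $M$ has neither loops nor coloops, then
\begin{equation}\label{eq:FSh}
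(\pi_{1(n-1)})_*\pi_d^*\,y(M)=h_M(\alpha+\beta-\alpha\beta)
\end{equation}
for a polynomial $h_M$ in one variable.
If $M$ has $c$ connected components, its \newword{$g$-polynomial} is $g_M(s)=(-1)^ch_M(-s)$.
One puts $g_M=0$ when there is a loop or a coloop.

Speyer \cite{KT1} proved that $g_M$ has nonnegative coefficients when $M$ is realizable in characteristic zero,
and conjectured the same for all matroids.
Our first main result proves the conjecture in a stronger form.

\begin{introg}
Let $M$ be a matroid with $c$ connected components and no loops or coloops.
The coefficient of $s^i$ in $g_M(s)$ is zero for $i<c$, and is positive for $c\le i\le\deg g_M$.
If $M$ is connected, then $g_M(s)=s+s(1+s)f(s)$, where $f$ has nonnegative coefficients.
\end{introg}

The $g$-polynomial was invented in order to prove the $f$-vector conjecture of \cite{TLS}, which we therefore obtain as well.

\begin{introf}
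A subdivision of the hypersimplex $\Poly(U_{d,n})$ into matroid polytopes has at most
\[
\frac{(n-i-1)!}{(d-i)!\,(n-d-i)!\,(i-1)!}
\]
interior faces of dimension $n-i$ for $1\le i\le\min(d,n-d)$, and none for larger~$i$.
\end{introf}

Our second main result says that the signs in \eqref{eq:FSh} are shared by all negative twists.

\begin{introsigns}
Let $M$ be a matroid of rank $d$ on $[n]$ with $c$ connected components, where $0<d<n$, and let $m\le0$.
Then the coefficient of $\alpha^i\beta^j$ in
\[
(\pi_{1(n-1)})_*\pi_d^*\big(y(M)\cdot[\OO(m)]\big)
\]
is either zero or has sign $(-1)^{i+j-c}$.
\end{introsigns}

The statement already fails at $m=1$, since the Tutte polynomial of $U_{2,4}$ is $\alpha^2+2\alpha+2\beta+\beta^2$.

Several cases of Speyer's conjecture were known.
Ferroni and Schr\"oter \cite{FeS} treated sparse paving matroids, and Ferroni \cite{Fer} Schubert matroids.
Recently Wang \cite{Wpaving} treated paving matroids, and Gao and Xie \cite{GX} split matroids.
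For arbitrary $M$, Berget and Fink \cite{BF} proved that the coefficient $\omega(M)$ of $s^d$ is nonnegative,
and Eur, Fink and Larson \cite{EFL} found a second proof.
The full conjecture, and with it the $f$-vector conjecture, were deduced in \cite{BF} from a reduction to $\omega$
due to Fink, Shaw and Speyer.
However, the revised form of that reduction \cite[Theorem 1.5]{FSS} requires $M/F$ to be connected for every proper flat $F$,
so the general case remained open; see the introduction of \cite{GX}.
We do not use the nonnegativity of $\omega$.

Our approach is to derive the signs in the second theorem of \cite{FS} from the first.
Section~\ref{sec:background} collects the results that we quote.
In Section~\ref{sec:LP}, linear programming expresses a negative twist of $y(M)$
as a signed sum over faces of the matroid polytope, each of which contributes its rank generating function.
In Section~\ref{sec:sorting} we sort the terms of this sum into packets, one for each critical point of a concave function.
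Section~\ref{sec:negative} shows that every packet has the right sign,
by means of the Hodge--Riemann relations of Adiprasito, Huh and Katz \cite{AHK}.
The main theorems are assembled in Sections~\ref{sec:signs} and~\ref{sec:g}, and Section~\ref{sec:subdivisions} concerns subdivisions.

Several of the techniques have a history.
Localizing at permutations rather than at bases is the method of \cite{BEST}.
Signed sums over the bounded cells cut out by two displaced fans appear in Wang's product rule \cite{Wweights};
see also \cite{BF}.
Morse theory and half-spaces in Bergman fans were used by Adiprasito and Bj\"orner \cite{AB}
to prove tropical Lefschetz theorems, and Sections~\ref{sec:sorting} and~\ref{sec:negative} are indebted to their point of view.
Remark~\ref{rem:hodge} gives the sources of the Hodge-theoretic argument.

\subsection{Notation}

We identify a matroid with its set of bases.
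Its ground set $E$ is nonempty and is usually $[n]=\{1,\dots,n\}$; its rank is $d$ and its rank function is $\rho_M$.
For $S\subseteq E$ and $p\in\RR^E$, put $e_S=\sum_{i\in S}e_i$ and $p(S)=\sum_{i\in S}p_i$.
The relative interior of a convex set $C$ is $C^\circ$.
We write $\NN[a,b]$ for the set of polynomials in $a$ and $b$ with nonnegative integer coefficients.
Results of \cite{FS} are numbered as in its arXiv version of April 2010.

\section{Background}\label{sec:background}

\subsection{The class $y(M)$ and its twists}

Let $\Poly(M)$ be the convex hull of the vectors $e_I$ for $I\in M$.
If $M$ has $c$ components, this polytope has dimension $n-c$.
Let $\Cone_I(M)$ be the cone spanned by $\Poly(M)-e_I$, and let $\hilb(\Cone_I(M))$ be the rational function
$\sum t^a$, summed over the lattice points $a$ of this cone. Put
\[
\theta_I=\prod_{i\in I}(u+t_i)\prod_{j\notin I}(1+vt_j)
\]
and, for $m\in\ZZ$,
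\begin{equation}\label{eq:Fdef}
F_M^{m,T}(u,v)=\sum_{I\in M}\hilb(\Cone_I(M))\,t^{(m-1)e_I}\,\theta_I .
\end{equation}
This is the localization formula for the equivariant Euler characteristic of
$y(M)[\OO(m)]\sum_{i,j}[\bw^i\mathsf S][\bw^j\mathsf Q^\vee]u^iv^j$,
where $\mathsf S$ and $\mathsf Q$ are the tautological bundles on $G(d,n)$.
In particular it is a Laurent polynomial in the $t_i$.
We write $F^m_M(u,v)$ for its value at $t_1=\dots=t_n=1$.
The following theorem contains what we need to know about $K$-theory.

\begin{theorem}[{\cite{FS}}]\label{thm:FS}\leavevmode
\begin{enumerate}
\renewcommand{\labelenumi}{{\rm(\alph{enumi})}}
\item $F^{1,T}_M$ is the weighted rank generating function
\[
R_M:=\sum_{A\subseteq E}t^{e_A}u^{d-\rho_M(A)}v^{|A|-\rho_M(A)}.
\]
\item If $0<d<n$, then $(\pi_{1(n-1)})_*\pi_d^*(y(M)[\OO(m)])=F^m_M(\alpha-1,\beta-1)$.
\item If $M$ has no loops or coloops, then $F^0_M(u,v)=h_M(1-uv)$.
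\item $F^m_{M\oplus M'}=F^m_MF^m_{M'}$.
\item For fixed $d$ and $n$, the polynomial $F^m_M$ depends linearly on the indicator function of $\Poly(M)$.
\end{enumerate}
\end{theorem}

These are Theorem 7.2, Lemma 5.1, Theorems 8.1 and 8.5, Proposition 9.2, and Section 4 of \cite{FS}, in that order.

The characteristic polynomial $\chi_M(q)=\sum_A(-1)^{|A|}q^{d-\rho_M(A)}$ is multiplicative on direct sums,
is divisible by $q-1$, and vanishes when $M$ has a loop. Note that
\begin{equation}\label{eq:char}
R_M\big|_{t=1,\ u=-q,\ v=-1}=(-1)^d\chi_M(q).
\end{equation}
The beta invariant $\beta(M)=(-1)^{d-1}\chi_M'(1)$ is nonnegative.
When $|E|\ge2$, it is positive exactly when $M$ is connected \cite{Crapo}.

\subsection{Chains and generalized permutohedra}

A \newword{chain} is a set $\cS=\{S_1\subsetneq\dots\subsetneq S_k\}$ of nonempty proper subsets of $E$; we allow $k=0$.
Put $S_0=\emptyset$ and $S_{k+1}=E$. The \newword{blocks} of $\cS$ are the sets $E_i=S_{i+1}\setminus S_i$, for $0\le i\le k$.
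They carry the minors $M_i=(M|S_{i+1})/S_i$, and we put
\[
M_\cS=M_0\oplus\dots\oplus M_k .
\]
The bases of $M_\cS$ are those $I\in M$ with $|I\cap S|=\rho_M(S)$ for all $S\in\cS$.
The matroid $M_\cS$ is loopless if and only if $M$ is loopless and every member of $\cS$ is a flat.

Let $V=\RR^E/\RR e_E$, so that $V^*=\{\psi\in\RR^E:\psi(E)=0\}$.
Write $\tau_\cS\subseteq V$ for the cone generated by the $e_S$ with $S\in\cS$, and $V_\cS$ for its linear span.
The cones $\tau_\cS$ form the braid fan.
A \newword{generalized permutohedron} is a lattice polytope $P\subset\RR^E$ all of whose edges have directions $e_i-e_j$.
Each cone of its normal fan is a union of cones $\tau_\cS$.
For example, $\Poly(M)$ is a generalized permutohedron, and the points of $\tau_\cS^\circ$ are maximized on its face $\Poly(M_\cS)$.

We identify an ordering $\sigma=(\sigma_1,\dots,\sigma_n)$ of $E$ with the maximal chain of sets
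$\sigma[j]=\{\sigma_1,\dots,\sigma_j\}$, for $1\le j<n$, and we put $y_{\sigma,j}=t_{\sigma_{j+1}}/t_{\sigma_j}$.
Let $p_\sigma$ be the vertex of $P$ which maximizes all the functions $p(\sigma[j])$, and let $I_\sigma$ be the unique basis of $M_\sigma$.
Define
\[
\Phi(M,P)=\sum_\sigma\frac{t^{-p_\sigma}\,\theta_{I_\sigma}}{\prod_j(1-y_{\sigma,j})}.
\]

\begin{lemma}\label{lem:perm}
For $m\le0$ we have $F^{m,T}_M=\Phi(M,(1-m)\Poly(M))$. For every chain $\cS$ we have
\[
\sum_{\sigma\supseteq\cS}\ \frac{\theta_{I_\sigma}}{\prod_{j:\,\sigma[j]\notin\cS}(1-y_{\sigma,j})}=R_{M_\cS}.
\]
\end{lemma}

\begin{proof}
The normal cone of $\Poly(M)$ at $e_I$ is the union of the $\tau_\sigma$ with $I_\sigma=I$.
So its indicator function is the sum of theirs, up to cones of lower dimension.
Taking polar cones preserves linear relations among indicator functions \cite[Chapter IV]{Bar}.
The polar of a lower dimensional cone contains a line, and hence is killed by the linear map $\hilb$ \cite[Section 6]{FS}.
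The polar of $\tau_\sigma$ is the unimodular cone generated by the $e_{\sigma_{j+1}}-e_{\sigma_j}$. Therefore
\[
\hilb(\Cone_I(M))=\sum_{\sigma:\,I_\sigma=I}\ \prod_j(1-y_{\sigma,j})^{-1}.
\]
Substituting into \eqref{eq:Fdef} gives the first claim and, by Theorem~\ref{thm:FS}(a), the case $\cS=\emptyset$ of the second.
In general, choosing $\sigma\supseteq\cS$ amounts to ordering each block, and the sum factors as $\prod_iR_{M_i}=R_{M_\cS}$.
\end{proof}

\subsection{Chow rings}\label{ssec:chow}

Let $M$ be loopless. Its \newword{Chow ring} $\CH(M)$ is the graded $\RR$-algebra with a generator $x_F$ for each nonempty proper flat $F$,
subject to the relations $x_Fx_G=0$ for incomparable $F$ and $G$, and
\begin{equation}\label{eq:linear}
\sum_F\psi(F)\,x_F=0\qquad\text{for all }\psi\in V^*.
\end{equation}
It has a degree map $\deg:\CH^{d-1}(M)\to\RR$.
For a set $\cF$ of nonempty proper flats, put $x_\cF=\prod_{F\in\cF}x_F$ and $\CH_\cF=\CH(M)/\Ann(x_\cF)$.
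This ring is zero unless $\cF$ is a chain.
Let $\ell=\sum_F\ell_Fx_F$ be the ample class with $\ell_F=|F|(n-|F|)$.

\begin{theorem}[{\cite{AHK}}]\label{thm:AHK}
Let $\cF$ be a chain of flats, with minors $M_i$, and let $r=d-1-|\cF|$.
Then $\CH_\cF\cong\bigotimes_i\CH(M_i)$, and this ring has top degree $r$.
For $2j\le r$, the map $\ell^{r-2j}:\CH_\cF^j\to\CH_\cF^{r-j}$ is an isomorphism, and the form
$(-1)^j\deg(x_\cF\,\ell^{r-2j}ab)$ is positive definite on the space of \newword{primitive} elements of $\CH^j_\cF$,
that is, those killed by $\ell^{r-2j+1}$.
\end{theorem}

Indeed, $\CH_\cF$ is the Chow ring of a star in the Bergman fan, that star is the product of the Bergman fans of the $M_i$,
and $\ell$ is ample on it. See \cite[Proposition 3.5, Section 7.2 and Theorem 8.8]{AHK}.
In the language of \cite{ADH}, the Bergman fan is Lefschetz.

The Hilbert series $H_M(q)$ of $\CH(M)$ satisfies
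$H_M=\sum_{F\ne\emptyset}\frac{\chi_{M|F}}{q-1}H_{M/F}$, where $F$ runs over flats and $H_{M/E}=1$ \cite{FMSV}.
Iterating this on each tensor factor gives
\begin{equation}\label{eq:hilbchow}
\sum_j\dim\CH_\cF^j\,q^j=\sum_{\cG\supseteq\cF}\frac{\chi_{M_\cG}(q)}{(q-1)^{|\cG|+1}},
\end{equation}
where $\cG$ runs over chains of flats.

\section{A linear programming computation}\label{sec:LP}

In this section and the next, $n\ge2$ and $P$ is a generalized permutohedron of dimension $n-1$.
Put $z(S)=\max_{p\in P}p(S)$.
We begin with a special case of Edmonds' polymatroid intersection theorem \cite{Edm}.

\begin{lemma}\label{lem:integral}
Let $\cS$ be a chain. For each $S\in\cS$, impose on the points of $P$ a condition $p(S)\ge c_S$ or $p(S)=c_S$, with $c_S\in\ZZ$.
Then all vertices of the resulting polytope are lattice points.
\end{lemma}

\begin{proof}
A vertex is the unique solution of the equations of the smallest face of $P$ containing it, together with the conditions which are tight at it.
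The face is parallel to a span of vectors $e_i-e_j$, so its equations prescribe integer coordinate sums on the parts of a partition of $E$.
The tight conditions, with the value of $p(E)$, do the same for a second partition.
The matrix of the combined system is the incidence matrix of a bipartite multigraph, which is totally unimodular.
\end{proof}

Fix $w\in V$ lying in no proper rational subspace.
As a linear function, defined on $P$ up to an additive constant, $w$ takes distinct values at the lattice points of $P$.
For such a lattice point $p$, put
\[
N_p=\{x\in V: p\text{ maximizes }x\text{ on }P\},\qquad C_p=w+N_p,
\]
and let $L_p$ be the span of $N_p$. The rational cone $N_p$ contains no line, because $\dim P=n-1$.

\begin{lemma}\label{lem:transverse}
If a rational polyhedral cone $\kappa\subseteq V$ meets $C_p$, then $\kappa$ and $L_p$ together span $V$, and $\kappa^\circ$ meets $C_p^\circ$.
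\end{lemma}

\begin{proof}
The rational cone $\kappa-N_p$ contains $w$. So it has full dimension, and $w$ lies in its interior, which is $\kappa^\circ-N_p^\circ$.
\end{proof}

Call a pair $(p,\cS)$, consisting of a lattice point of $P$ and a chain, \newword{admissible} if
\[
\tau_\cS\cap C_p\neq\emptyset\qquad\text{and}\qquad\tau_\cS\cap N_p=\{0\}.
\]
Some point of $P$ maximizes all the $e_S$, for $S\in\cS$, at once.
Hence the second condition holds if and only if $p(S)<z(S)$ for every $S\in\cS$.

\begin{prop}\label{prop:LP}
For every matroid $M$ on $E$,
\[
\Phi(M,P)=\sum_{(p,\cS)\ \mathrm{admissible}}(-1)^{|\cS|}\,t^{-p}\,R_{M_\cS}.
\]
\end{prop}

\begin{proof}
Fix an ordering $\sigma$, abbreviate $y_{\sigma,j}$ to $y_j$, and put $a_j(p)=z(\sigma[j])-p(\sigma[j])\ge0$.
Then $t^{p}=t^{p_\sigma}\prod_j y_j^{a_j(p)}$.
To each admissible pair $(p,\cS)$ with $\cS\subseteq\sigma$, attach the set
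\[
B(p,\cS)=\left\{b\in\ZZ^{n-1}:\ \begin{array}{ll} b_j=a_j(p)-1&\text{if }\sigma[j]\in\cS,\\ b_j\ge a_j(p)&\text{if }\sigma[j]\notin\cS\end{array}\right\}.
\]
It is contained in $\NN^{n-1}$, by admissibility. We claim that these sets partition $\NN^{n-1}$.

Given $b\in\NN^{n-1}$, consider the polytope
\[
P_b=\{p\in P: a_j(p)\le b_j+1\text{ for all }j\},
\]
which contains $p_\sigma$.
By Lemma~\ref{lem:integral}, $w$ has a unique minimizer $p$ on $P_b$, and $p$ is a lattice point.
Let $\cS$ consist of those $\sigma[j]$ for which $a_j(p)=b_j+1$. Then $p(S)<z(S)$ for $S\in\cS$.
Linear programming duality supplies multipliers $x_S\ge0$, for $S\in\cS$, such that $p$ maximizes $\sum x_Se_S-w$ on $P$.
This says that $\tau_\cS$ meets $C_p$. So $(p,\cS)$ is admissible, and $b\in B(p,\cS)$.

Conversely, suppose that $(p,\cS)$ is admissible and $b\in B(p,\cS)$.
Then $p\in P_b$, and $\cS$ indexes the inequalities which are tight at $p$.
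Choose $x\in\tau_\cS\cap C_p$. For any $p'\in P_b$, tightness gives the second inequality in
\[
\langle w,p'-p\rangle\ge\langle x,p'-p\rangle\ge0,
\]
and $x-w\in N_p$ gives the first. So $p$ is the minimizer of $w$ on $P_b$, and $(p,\cS)$ is the pair found above. This proves the claim.

Now sum $\prod_j y_j^{-b_j}$ over $b\in\NN^{n-1}$ one piece at a time, and multiply by $\prod_j(1-y_j^{-1})$. We get
\[
1=\sum_{(p,\cS)}\ \prod_jy_j^{-a_j(p)}\prod_{\sigma[j]\in\cS}(y_j-1),
\]
or, equivalently,
\[
t^{-p_\sigma}=\sum_{(p,\cS)}(-1)^{|\cS|}\,t^{-p}\prod_{\sigma[j]\in\cS}(1-y_j),
\]
where both sums are over the admissible pairs with $\cS\subseteq\sigma$.
Insert this into the definition of $\Phi(M,P)$, exchange the sums, and apply Lemma~\ref{lem:perm}.
\end{proof}

\begin{example}
Let $M=U_{1,2}$ and $P=\Poly(M)$, and suppose that $w_1<w_2$.
The admissible pairs are $(e_1,\emptyset)$ and $(e_1,\{\{2\}\})$. Accordingly,
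\[
F^{0,T}_M=t_1^{-1}\big((u+t_1+t_2+vt_1t_2)-(u+t_2)(1+vt_1)\big)=1-uv,
\]
and $g_M(s)=s$.
\end{example}

\section{Sorting chains}\label{sec:sorting}

The terms in Proposition~\ref{prop:LP} have both signs.
We will group them according to where a certain concave function attains its maximum.

Fix a lattice point $p\in P$.
Let $f_1,\dots,f_r\in L_p^*$ define the facets of $N_p$, with $f_i\ge0$ on $N_p$, and let $\lambda\in L_p^*$ be nonnegative on $N_p$.
Define a function on $C_p^\circ$ by
\[
\varphi_p(x)=\lambda(x-w)+\sum_i\log f_i(x-w),
\]
and write $\nabla_x\in L_p^*$ for its derivative at $x$. (If $L_p=0$, then $C_p^\circ=\{w\}$ and $\varphi_p=0$.)
Since $N_p$ contains no line, the $f_i$ span $L_p^*$. Thus $\varphi_p$ is strictly concave, and
\begin{equation}\label{eq:increasing}
\nabla_x\text{ is strictly positive on }N_p\setminus\{0\}.
\end{equation}

\begin{lemma}\label{lem:max}
Let $\kappa$ be a rational polyhedral cone which meets $C_p$.
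Then $\varphi_p$ has a maximizer on $\kappa\cap C_p^\circ$ if and only if $\kappa\cap N_p=\{0\}$. The maximizer is unique.
\end{lemma}

\begin{proof}
The set $\kappa\cap C_p^\circ$ is nonempty by Lemma~\ref{lem:transverse}.
If $\kappa\cap N_p=\{0\}$, then $\kappa\cap C_p$ is compact, and on this set $\varphi_p$ tends to $-\infty$ at the relative boundary of $C_p$.
Otherwise, \eqref{eq:increasing} shows that moving in a direction of $\kappa\cap N_p$ always increases $\varphi_p$.
Uniqueness follows from strict concavity.
\end{proof}

\begin{lemma}\label{lem:generic}
We can choose $\lambda$ so that, whenever $\cS\subsetneq\cS'$ are chains and $x\in\tau_\cS\cap C_p^\circ$,
the derivative $\nabla_x$ is not identically zero on $L_p\cap V_{\cS'}$.
\end{lemma}

\begin{proof}
Fix $\cS\subsetneq\cS'$ such that $\tau_\cS$ meets $C_p^\circ$.
By Lemma~\ref{lem:transverse} we have $V_\cS+L_p=V$, so $\dim(L_p\cap V_{\cS'})>\dim(L_p\cap V_\cS)$.
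If $\lambda$ fails the condition, then its restriction to $L_p\cap V_{\cS'}$ lies in the image of the smooth map
\[
V_\cS\cap C_p^\circ\longrightarrow(L_p\cap V_{\cS'})^*,\qquad x\longmapsto-\sum_i\frac{f_i}{f_i(x-w)} .
\]
The source has dimension $\dim(L_p\cap V_\cS)$, so these $\lambda$ form a set of measure zero.
There are finitely many pairs of chains, and the $\lambda$ which are nonnegative on $N_p$ form a cone with nonempty interior.
\end{proof}

From now on we fix such a $\lambda$ for each $p$.
Call $(p,\cS)$ \newword{critical} if there is a point $x\in\tau_\cS^\circ\cap C_p^\circ$ such that $\nabla_x$ vanishes on $L_p\cap V_\cS$.
By strict concavity, $x$ is unique.
As $V_\cS+L_p=V$, there is a unique $\psi\in V^*$ which equals $\nabla_x$ on $L_p$ and vanishes on $V_\cS$.
We call $\psi$ the \newword{slope} of the pair. Lemma~\ref{lem:generic} implies that
\begin{equation}\label{eq:slope}
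\psi(S)\ne0\quad\text{whenever $S\notin\cS$ and $\cS\cup\{S\}$ is a chain.}
\end{equation}
The \newword{packet} of a critical pair $(p,\cS)$ is the set of pairs $(p,\cS')$ such that $\cS'\supseteq\cS$
and $\psi(S)<0$ for all $S\in\cS'\setminus\cS$.

\begin{prop}\label{prop:packets}
The set of admissible pairs is the disjoint union of the packets.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:max}, $(p,\cS')$ is admissible if and only if $\varphi_p$ has a maximizer on $\tau_{\cS'}\cap C_p^\circ$.
This maximizer lies in $\tau_\cS^\circ$ for exactly one $\cS\subseteq\cS'$.

So let $\cS\subseteq\cS'$ and $x\in\tau_\cS^\circ\cap C_p^\circ$, and let us decide when $x$ is the maximizer.
For $S\in\cS'\setminus\cS$, choose $e'_S\in L_p$ congruent to $e_S$ modulo $V_\cS$; this is possible by Lemma~\ref{lem:transverse}.
The directions in which one can move from $x$ within $\tau_{\cS'}\cap C_p^\circ$ form the cone
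\[
L_p\cap(V_\cS+\tau_{\cS'})=(L_p\cap V_\cS)+\sum_{S\in\cS'\setminus\cS}\RR_{\ge0}\,e'_S .
\]
By concavity, $x$ is the maximizer if and only if $\nabla_x\le0$ on this cone.
That happens if and only if $(p,\cS)$ is critical, with critical point $x$, and $\psi(S)=\nabla_x(e_S')\le0$ for all $S\in\cS'\setminus\cS$.
By \eqref{eq:slope} these inequalities are then strict.
\end{proof}

A \newword{weight} on a finite set $E$ is a vector $\psi\in\RR^E$ with $\psi(E)=0$ and with $\psi(S)\ne0$ for every nonempty proper subset $S$.
A chain is \newword{negative} if $\psi$ is negative on all its members; the empty chain is negative.
For a matroid $M$ and a weight $\psi$ on its ground set, put
\[
D(M,\psi)=\sum_{\cS\ \mathrm{negative}}(-1)^{|\cS|}R_{M_\cS}.
\]

Let $(p,\cS)$ be critical, with slope $\psi$ and blocks $E_0,\dots,E_k$.
Since $\psi$ vanishes on $V_\cS$, we have $\psi(E_i)=0$, and $\psi(S_i\cup A)=\psi(A)$ for $A\subseteq E_i$.
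So \eqref{eq:slope} says that $\psi$ restricts to a weight on each block, which we also call $\psi$.
To choose a member of the packet is to choose a negative chain in each block. Hence
\begin{equation}\label{eq:packet}
\sum_{(p,\cS')\text{ in the packet}}(-1)^{|\cS'|}R_{M_{\cS'}}=(-1)^k\prod_{i=0}^kD(M_i,\psi).
\end{equation}
Combining this with Propositions~\ref{prop:LP} and~\ref{prop:packets}, we obtain our basic formula.

\begin{cor}\label{cor:morse}
For every matroid $M$ on $E$,
\[
-\Phi(M,P)=\sum_{(p,\cS)\ \mathrm{critical}}t^{-p}\prod_{i=0}^{|\cS|}\big(-D(M_i,\psi)\big),
\]
where in each term $\psi$ is the slope of $(p,\cS)$ and the $M_i$ are the minors of $M$ on the blocks of $\cS$.
\end{cor}

\section{Negative chains}\label{sec:negative}

Let $M$ be a matroid of rank $d$ and $\psi$ a weight on its ground set. Define
\begin{equation}\label{eq:mu}
\mu_{M,\psi}(q)=\frac{(-1)^{d-1}}{q-1}\sum_{\cS\ \mathrm{negative}}(-1)^{|\cS|}\chi_{M_\cS}(q).
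\end{equation}
Since $\chi_{M_\cS}$ is divisible by $(q-1)^{|\cS|+1}$, this is a polynomial with integer coefficients, and
\begin{equation}\label{eq:mubeta}
\mu_{M,\psi}(1)=\beta(M).
\end{equation}
We will show that its coefficients are nonnegative, and then that it determines $D(M,\psi)$.

\begin{theorem}\label{thm:mu}
For every matroid $M$ and every weight $\psi$, we have $\mu_{M,\psi}(q)\in\NN[q]$.
\end{theorem}

\begin{remark}\label{rem:hodge}
For a complex hyperplane arrangement, the coefficients of $\mu_{M,\psi}$ should be thought of as the Hodge numbers
of a unitary local system of rank one on the complement, with small monodromy in the direction $\psi$; compare \cite{EV}.
Theorem~\ref{thm:mu} is also a numerical counterpart of the half-space Lefschetz theorems of \cite{AB}.
We give a direct proof. The complex below imitates the weight spectral sequence, and the Laplacian argument is the one used for
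polarized Hodge--Lefschetz modules by Guill\'en and Navarro Aznar \cite{GN} and, in tropical geometry, by Amini and Piquerez \cite{AP}.
\end{remark}

\begin{proof}
If $M$ has a loop then $\mu_{M,\psi}=0$, so assume that $M$ is loopless.
Then only chains of flats contribute to \eqref{eq:mu}.
We will build a complex whose graded Euler characteristic is $(-1)^{d-1}\mu_{M,\psi}$, and show that its cohomology lies in degree $d-1$.

\medskip\noindent\emph{The complex.}
Take the exterior algebra on symbols $\xi_F$, one for each nonempty proper flat, with its monomial basis $\xi_\cF$. Put
\[
K=\bigoplus_\cF\CH_\cF\,\xi_\cF .
\]
This is the quotient of $\CH(M)\otimes\bw(\xi_F)$ by $\bigoplus_\cF\Ann(x_\cF)\,\xi_\cF$.
The $\CH(M)$-linear operators $\epsilon_F=\xi_F\wedge(\cdot)$ and $\iota_F=x_F\,\partial/\partial\xi_F$ preserve the latter submodule,
so they act on $K$. Writing $\{\ ,\ \}$ for the anticommutator, we have
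\[
\{\epsilon_F,\epsilon_G\}=\{\iota_F,\iota_G\}=0,\qquad\{\epsilon_F,\iota_G\}=\delta_{FG}\,x_F .
\]
Give $\CH^j_\cF\,\xi_\cF$ the \newword{degree} $2j+|\cF|$. Then $\epsilon_F$ and $\iota_F$ both raise degree by one.

Let $c_F=|\psi(F)|^{1/2}$, which is nonzero. Put $\epsilon_\pm=\sum c_F\epsilon_F$ and $\iota_\pm=\sum c_F\iota_F$,
where the sums are over the flats with $\pm\psi(F)>0$, and define
\[
\delta=\epsilon_++\iota_-,\qquad\delta'=\iota_+-\epsilon_- .
\]
Then $\delta^2=0$ and, by \eqref{eq:linear},
\begin{equation}\label{eq:anticommute}
\{\delta,\delta'\}=\sum_F\psi(F)x_F=0 .
\end{equation}
Moreover, multiplication by $\ell$ is null-homotopic:
\begin{equation}\label{eq:homotopy}
\ell=\{\delta,\eta\},\qquad\text{where}\quad\eta=\sum_{\psi(F)>0}\frac{\ell_F}{c_F}\,\iota_F+\sum_{\psi(F)<0}\frac{\ell_F}{c_F}\,\epsilon_F .
\end{equation}

\medskip\noindent\emph{The Euler characteristic.}
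Let $\cF_-$ be the set of $F\in\cF$ with $\psi(F)<0$.
Put a second grading on $K$ by placing $\CH^j_\cF\,\xi_\cF$ in \newword{level} $j+|\cF_-|$. The differential $\delta$ preserves level.
Recording level by the exponent of $q$ and using \eqref{eq:hilbchow}, we find that the Euler characteristic of $K$ is
\[
\sum_\cF(-1)^{|\cF|}q^{|\cF_-|}\sum_j\dim\CH_\cF^j\,q^j
=\sum_\cG\frac{\chi_{M_\cG}(q)}{(q-1)^{|\cG|+1}}\sum_{\cF\subseteq\cG}(-1)^{|\cF|}q^{|\cF_-|}.
\]
The inner sum on the right is $(1-q)^{|\cG|}$ if $\cG$ is negative, and is zero otherwise.
So the Euler characteristic is $(-1)^{d-1}\mu_{M,\psi}(q)$.

\medskip\noindent\emph{The cohomology.}
Let $H$ act on the degree $k$ part of $K$ as the scalar $k-(d-1)$.
By the hard Lefschetz statement in Theorem~\ref{thm:AHK}, there is an operator $\Lambda$, preserving each summand $\CH_\cF\,\xi_\cF$, with
\[
[\ell,\Lambda]=H,\qquad[H,\ell]=2\ell,\qquad[H,\Lambda]=-2\Lambda .
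\]
Thus $K$ and $\End(K)$ are representations of $\mathfrak{sl}_2$. Let $W=\exp(\ell)\exp(-\Lambda)\exp(\ell)$.
In any finite dimensional representation, if $a$ is a lowest weight vector of weight $-r$, then
\[
W(\ell^ia)=(-1)^i\frac{i!}{(r-i)!}\,\ell^{r-i}a\qquad(0\le i\le r).
\]
In particular, $Wb=-\Lambda b$ when $b$ is a highest weight vector of weight $1$.

Let $J$ act on $\CH_\cF^j\,\xi_\cF$ by $(-1)^j$.
It commutes with each $\epsilon_F$ and anticommutes with each $\iota_F$.
It also anticommutes with $\ell$ and $\Lambda$, so $JWJ=W^{-1}$.

Define a symmetric bilinear form on $K$ by making the summands orthogonal and setting $(a\xi_\cF,b\xi_\cF)=\deg(x_\cF ab)$.
The operators $\epsilon_F$ and $\iota_F$ are adjoint for this form, so the adjoint of $\delta$ is $\delta^t=\iota_++\epsilon_-$.
Now put
\[
\langle a,b\rangle=(a,WJb).
\]
The summands of the Lefschetz decomposition are orthogonal for $\langle\ ,\ \rangle$.
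If $a,b\in\CH^j_\cF$ are primitive and $r=d-1-|\cF|-2j$, then
\[
\langle\ell^ia\,\xi_\cF,\ell^ib\,\xi_\cF\rangle=\frac{i!}{(r-i)!}\,(-1)^j\deg(x_\cF\,\ell^rab).
\]
So, by Theorem~\ref{thm:AHK}, $\langle\ ,\ \rangle$ is a positive definite inner product.

Since $WJ=JW^{-1}$ is an involution, the adjoint of $\delta$ for this inner product is
\[
\delta^*=WJ\delta^tJW^{-1}=-W\delta'W^{-1}.
\]
The operator $\delta'$ commutes with $\ell$ and raises degree by one, so it is either zero or a highest weight vector of weight $1$ in $\End(K)$.
Hence $\delta^*=[\Lambda,\delta']$, and so $[\ell,\delta^*]=[H,\delta']=\delta'$.
The Laplacian $\Delta=\{\delta,\delta^*\}$ therefore satisfies
\[
[\ell,\Delta]=\{\delta,\delta'\}=0,
\]
by \eqref{eq:anticommute}. It also commutes with $H$.
A vector of weight zero in $\End(K)$ which is killed by $\ell$ is invariant, so $\Delta$ commutes with $\Lambda$ as well.
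Thus $\ker\Delta$ is a representation of $\mathfrak{sl}_2$.

As for any finite dimensional complex with an inner product, $\ker\Delta$ consists of cocycles and maps isomorphically to the cohomology.
If $a\in\ker\Delta$, then $\ell a\in\ker\Delta$, while $\ell a=\delta\eta a$ by \eqref{eq:homotopy}. So $\ell a=0$.
It follows that $H=[\ell,\Lambda]$ vanishes on $\ker\Delta$; that is, the cohomology of $K$ lies in degree $d-1$.
The coefficient of $q^i$ in $\mu_{M,\psi}$ is therefore the dimension of the cohomology in level $i$.
\end{proof}

\begin{example}\label{ex:fano1}
Let $M$ be the Fano matroid, and let $\psi$ be $4$ on the elements of a basis and $-3$ on the remaining four elements.
There are four negative points, four negative lines, and nine incidences between them. Hence
\[
\mu_{M,\psi}(q)=(q-2)(q-4)+8(1-q)(q-2)+9(1-q)^2=1+2q^2 .
\]
\end{example}

\begin{prop}\label{prop:D}
Suppose that $|E|\ge2$, and let $A_+=\{i:\psi_i>0\}$. Then
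\[
D(M,\psi)=t^{e_{A_+}}\,(-v)^{|A_+|-d}\,(1-uv)\,\mu_{M,\psi}(uv).
\]
\end{prop}

\begin{proof}
Write $\rho_\cS$ for the rank function of $M_\cS$, so that
\begin{equation}\label{eq:rank}
\rho_\cS(A)=\sum_j\big(\rho_M(S_j\cup(A\cap E_j))-\rho_M(S_j)\big).
\end{equation}
The coefficient of $t^{e_A}$ in $D(M,\psi)$ is
\begin{equation}\label{eq:coefA}
v^{|A|-d}\sum_{\cS\ \mathrm{negative}}(-1)^{|\cS|}(uv)^{d-\rho_\cS(A)}.
\end{equation}
For $A\ne A_+$, we cancel this sum by an involution on negative chains which changes $|\cS|$ by one and preserves $\rho_\cS(A)$.

Suppose that some $i\in A$ has $\psi_i<0$, and let $E_j$ be the block containing $i$.
If $E_j\ne\{i\}$, insert the set $S_j\cup\{i\}$ into the chain; it is negative because $\psi(S_j)\le0$.
If $E_j=\{i\}$, delete $S_j\cup\{i\}$ from the chain.
This set is indeed a member, because $\psi(E\setminus\{i\})>0$ prevents $\{i\}$ from being the last block.
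Since $i\in A$, the insertion replaces one term of \eqref{eq:rank} by two terms which telescope to it.

Otherwise, some $i\notin A$ has $\psi_i>0$. We then insert or delete $S_{j+1}\setminus\{i\}$ in the same way.
An inserted set is negative because $\psi(S_{j+1})\le0$, and $\{i\}$ cannot be the first block because $\psi_i>0$.
Since $i\notin A$, the insertion only adds a zero term to \eqref{eq:rank}.

So $D(M,\psi)=t^{e_{A_+}}v^{|A_+|-d}\,\Psi(uv)$ for some polynomial $\Psi$.
Set $t=1$, $u=-q$ and $v=-1$. By \eqref{eq:char} and \eqref{eq:mu}, the left side becomes $(1-q)\mu_{M,\psi}(q)$, and this determines $\Psi$.
\end{proof}

\section{Proof of Theorem~\ref{thm:signs}}\label{sec:signs}

\begin{theorem}\label{thm:signs}
Let $M$ be a matroid of rank $d$ on $[n]$ with $c$ connected components, where $0<d<n$, and let $m\le0$.
Then the coefficient of $\alpha^i\beta^j$ in $(\pi_{1(n-1)})_*\pi_d^*(y(M)[\OO(m)])$ is either zero or has sign $(-1)^{i+j-c}$.
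\end{theorem}

The polytope which supplies the twist need not have anything to do with $M$, as the next result shows.
In this section, $\alpha=u+1$ and $\beta=v+1$ are regarded as indeterminates.

\begin{theorem}\label{thm:general}
Let $M$ be any matroid on $[n]$, with $n\ge2$, and let $P$ be any generalized permutohedron of dimension $n-1$.
Then $-\Phi(M,P)|_{t=1}\in\NN[-\alpha,-\beta]$.
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:morse}, it suffices to show that $-D(N,\psi)|_{t=1}\in\NN[-\alpha,-\beta]$ for every matroid $N$ and weight $\psi$.
If $N$ has one element, then $D(N,\psi)|_{t=1}$ is $\alpha$ or $\beta$, and we are done.
Otherwise, Proposition~\ref{prop:D} gives
\[
-D(N,\psi)|_{t=1}=(uv-1)\cdot(-v)^{r}\mu_{N,\psi}(uv)
\]
for some integer $r$. The left side is a polynomial in $u$ and $v$, so $(-v)^r\mu_{N,\psi}(uv)$ involves no negative power of $v$.
By Theorem~\ref{thm:mu}, it lies in $\NN[-u,-v]$. Finally,
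\[
-u=1-\alpha,\qquad-v=1-\beta,\qquad uv-1=-\alpha-\beta+\alpha\beta
\]
all lie in $\NN[-\alpha,-\beta]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:signs}]
By parts (b) and (d) of Theorem~\ref{thm:FS}, we need only show that $-F^m_N\in\NN[-\alpha,-\beta]$ for each connected component $N$ of $M$.
If $N$ has one element, then $F^m_N$ is $\alpha$ or $\beta$.
Otherwise, apply Lemma~\ref{lem:perm} and Theorem~\ref{thm:general} with $P=(1-m)\Poly(N)$,
which has the required dimension because $N$ is connected.
\end{proof}

\section{Proof of Theorem~\ref{thm:g}}\label{sec:g}

\begin{theorem}\label{thm:g}
Let $M$ be a matroid with $c$ connected components and no loops or coloops.
The coefficient of $s^i$ in $g_M(s)$ is zero for $i<c$, and is positive for $c\le i\le\deg g_M$.
If $M$ is connected, then $g_M(s)=s+s(1+s)f(s)$, where $f$ has nonnegative coefficients.
\end{theorem}

By Theorem~\ref{thm:FS}(d), $g_M$ is multiplicative on direct sums.
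So we may assume throughout this section that $M$ is connected and $n\ge2$.
We take $P=\Poly(M)$. Its only lattice points are the vertices $e_I$, and we use $I$ in place of $e_I$ as a subscript.
Note that $L_I=V$. Define
\[
\gamma_k(q)=\sum_{\substack{(I,\cS)\ \mathrm{critical}\\|\cS|=k}}\ \prod_{i=0}^k\mu_{M_i,\psi}(q),
\]
where $\psi$ is the slope of $(I,\cS)$. By Theorem~\ref{thm:mu}, $\gamma_k\in\NN[q]$.

Set $t=1$, $u=-(1+s)$ and $v=-1$ in Corollary~\ref{cor:morse}.
By Lemma~\ref{lem:perm} and Theorem~\ref{thm:FS}(c), the left side becomes $-h_M(-s)=g_M(s)$.
By \eqref{eq:char} and \eqref{eq:mu}, each factor $-D(M_i,\psi)$ becomes $s\,\mu_{M_i,\psi}(1+s)$. Thus
\begin{equation}\label{eq:gformula}
g_M(s)=\sum_{k\ge0}s^{k+1}\,\gamma_k(1+s).
\end{equation}
This already proves that the coefficients of $g_M$ are nonnegative. The rest of the theorem comes from two facts about the $\gamma_k$.

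\begin{lemma}\label{lem:constant}
We have $\gamma_0(0)=1$, and $\gamma_k(0)=0$ for $k\ge1$.
Every block of a critical pair has at least two elements.
\end{lemma}

\begin{proof}
Let $(I,\cS)$ be critical, with slope $\psi$ and $|\cS|=k$.
The cone $N_I$ contains $e_i$ for $i\in I$ and $-e_j$ for $j\notin I$.
So \eqref{eq:increasing} shows that $\psi$ is positive on the elements of $I$ and negative on all the others.
Since $\psi$ sums to zero on each block, no block is a singleton, and Proposition~\ref{prop:D} applies to every $M_i$.
Comparing coefficients of $t^{e_I}$ in \eqref{eq:packet}, and writing $q=uv$, we get
\[
(1-q)^{k+1}\prod_{i=0}^k\mu_{M_i,\psi}(q)=\sum_{(I,\cS')\text{ in the packet}}(-1)^{|\cS'|-k}\,q^{\,d-\rho_{\cS'}(I)} .
\]
The exponent on the right is zero exactly when $|I\cap S|=\rho_M(S)$ for all $S\in\cS'$.
As $(I,\cS')$ is admissible, this happens only for $\cS'=\emptyset$.
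So the constant term is $1$ if $k=0$, and is $0$ otherwise.
Finally, $(I,\emptyset)$ is critical if and only if $0\in C_I^\circ$, and this holds for exactly one basis, the one minimizing $w$.
\end{proof}

\begin{lemma}\label{lem:interval}
If $k\ge1$ and $\gamma_k\ne0$, then $\gamma_{k-1}\ne0$.
\end{lemma}

\begin{proof}
For a cone $\kappa$ of the normal fan of $P$, write $V_\kappa$ for its span.
Call $\kappa$ \newword{occupied} if, for some basis $I$, the function $\varphi_I$ has a maximizer on $V_\kappa\cap C_I^\circ$
and this maximizer lies in $\kappa$.

We first show that $\gamma_k\neq0$ if and only if there is an occupied cone of dimension $k$.
By \eqref{eq:mubeta} and Lemma~\ref{lem:constant}, $\gamma_k\ne0$ if and only if there is a critical pair $(I,\cS)$
with $|\cS|=k$ and with all $k+1$ minors $M_i$ connected.
The connectedness condition says that the face $\Poly(M_\cS)$ has codimension $k$ in $P$.
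In that case its normal cone $\kappa$ has $V_\kappa=V_\cS$, and is occupied.
Conversely, let $\kappa$ be occupied and of dimension $k$, with maximizer $x$.
Then $x\in\tau_\cS\subseteq\kappa$ for some chain $\cS$ of size $k$, and $\nabla_x$ vanishes on $V_\cS$.
By Lemma~\ref{lem:generic}, $x$ lies in no proper face of $\tau_\cS$.
So $(I,\cS)$ is critical, $x\in\kappa^\circ$, and $\kappa$ is the normal cone of $\Poly(M_\cS)$, as required.

Now let $\kappa$ be occupied and of positive dimension, with basis $I$ and maximizer $x_0\in\kappa^\circ$.
Write $\partial\kappa$ for its relative boundary. We will find an occupied facet of $\kappa$, using the following observation.

\begin{quote}
Let $\phi$ be concave on a convex set $U\subseteq V_\kappa$ containing $x_0$.
Suppose that $x_1$ maximizes $\phi$ on $U\cap\partial\kappa$ and that $\phi(x_1)<\phi(x_0)$.
Let $\kappa'$ be a facet containing $x_1$.
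Then $x_1$ maximizes $\phi$ on $U\cap V_{\kappa'}$, and all such maximizers lie in $\kappa'$.
\end{quote}

To see this, note that any $x\in U$ with $\phi(x)\ge\phi(x_1)$ lies in $\kappa$.
Otherwise the segment from $x_0$ to $x$ would cross $\partial\kappa$ at a point where $\phi>\phi(x_1)$.
If also $x\in V_{\kappa'}$, then $x\in\kappa'$, and so $\phi(x)=\phi(x_1)$.

By Lemma~\ref{lem:max}, $V_\kappa\cap N_I=\{0\}$, so $V_\kappa\cap C_I$ is bounded. There are two cases.

Suppose that $C_I$ meets $\partial\kappa$. Applying Lemma~\ref{lem:max} to the facets which meet $C_I$,
we see that $\varphi_I$ has a maximizer $x_1$ on $\partial\kappa\cap C_I^\circ$, and $\varphi_I(x_1)<\varphi_I(x_0)$ by strict concavity.
The observation, with $\phi=\varphi_I$ and $U=V_\kappa\cap C_I^\circ$, shows that $\kappa'$ is occupied.

Suppose instead that $C_I$ misses $\partial\kappa$. For any basis $J$, put
\[
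\phi_J(x)=\langle x-w,e_J\rangle-\max_{p\in P}\langle x-w,p\rangle .
\]
This is a concave piecewise linear function on $V$, which is zero on $C_J$ and negative elsewhere.
On $V_\kappa$ the zero set of $\phi_I$ is nonempty and bounded, so all its superlevel sets there are compact.
Hence the observation applies with $\phi=\phi_I$ and $U=V_\kappa$.
It yields a facet $\kappa'$ such that the set $Z$ of maximizers of $\phi_I$ on $V_{\kappa'}$ is nonempty, bounded and contained in $\kappa'$.

Write $V_{\kappa'}=V_{\cS}$ for a chain $\cS$, and minimize $w$ over those $p\in P$ with $p(S)=|I\cap S|$ for all $S\in\cS$.
By Lemma~\ref{lem:integral}, the minimizer is $e_J$ for a basis $J$.
By linear programming duality, $V_{\kappa'}$ meets $C_J$.
Since $\phi_I-\phi_J$ is constant on $V_{\kappa'}$, we conclude that $Z=V_{\kappa'}\cap C_J$.
As $Z$ is bounded, Lemma~\ref{lem:max} gives a maximizer of $\varphi_J$ on $V_{\kappa'}\cap C_J^\circ$.
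It lies in $Z\subseteq\kappa'$, so $\kappa'$ is occupied.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:g}]
Lemma~\ref{lem:constant} and \eqref{eq:gformula} give $g_M(s)=s+s(1+s)f(s)$, where
\[
f(s)=\frac{\gamma_0(1+s)-1}{1+s}+\sum_{k\ge1}s^k\,\frac{\gamma_k(1+s)}{1+s}\ \in\ \NN[s].
\]
If $\gamma_k\ne0$, then $s^{k+1}\gamma_k(1+s)$ has positive coefficients in all degrees from $k+1$ up to its own degree.
By Lemma~\ref{lem:interval}, the $k$ with $\gamma_k\neq0$ form an interval starting at $0$.
So $g_M$ has no constant term and has positive coefficients in all degrees from $1$ to $\deg g_M$.
The statement for $c$ components follows by taking products.
\end{proof}

\section{Subdivisions}\label{sec:subdivisions}

We finish by applying Theorem~\ref{thm:g} to matroid subdivisions. The deduction is Speyer's \cite{KT1}.
Let $M$ have no loops or coloops, and subdivide $\Poly(M)$ into matroid polytopes.
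A face of the subdivision is \newword{interior} if it is not contained in the relative boundary of $\Poly(M)$.
The matroid $N$ of an interior face has no loops or coloops either.
The indicator function of $\Poly(M)$ is the sum of those of the interior faces, with the signs $(-1)^{\dim\Poly(M)-\dim\Poly(N)}$.
These signs cancel against the ones in the definition of $g$, so parts (c) and (e) of Theorem~\ref{thm:FS} give
\begin{equation}\label{eq:covaluative}
g_M(s)=\sum_{\Poly(N)\ \mathrm{interior}}g_N(s).
\end{equation}

\begin{theorem}\label{thm:faces}
Let $M$ be a matroid on $[n]$ without loops or coloops.
In any subdivision of $\Poly(M)$ into matroid polytopes, the number of interior faces of dimension $n-i$
is at most the coefficient of $s^i$ in $g_M(s)$.
\end{theorem}

\begin{proof}
Compare coefficients of $s^i$ in \eqref{eq:covaluative}.
By Theorem~\ref{thm:g}, every term on the right contributes a nonnegative integer.
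A face of dimension $n-i$ has a matroid with $i$ components, and so contributes at least $1$.
\end{proof}

For $0<d<n$, Speyer \cite[Proposition 10.1]{KT1} computed that
\[
g_{U_{d,n}}(s)=\sum_{i=1}^{\min(d,n-d)}\frac{(n-i-1)!}{(d-i)!\,(n-d-i)!\,(i-1)!}\,s^i .
\]

\begin{cor}\label{cor:fvector}
Let $0<d<n$. A subdivision of $\Poly(U_{d,n})$ into matroid polytopes has at most
$\frac{(n-i-1)!}{(d-i)!\,(n-d-i)!\,(i-1)!}$ interior faces of dimension $n-i$ for $1\le i\le\min(d,n-d)$, and none for larger $i$.
\end{cor}

The bounds are sharp, being attained by subdivisions into polytopes of series-parallel matroids \cite{TLS}.

\begin{example}
We return to the Fano matroid $M$.
Cut $\Poly(U_{3,7})$ along the seven hyperplanes $p(F)=2$, where $F$ is a line of $M$.
The interior faces are $\Poly(M)$, seven series-parallel facets with $g=s$, and seven walls with $g=s^2$.
Since $g_{U_{3,7}}=10s+12s^2+3s^3$, equation \eqref{eq:covaluative} gives
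\[
g_M(s)=3s+5s^2+3s^3=s\big(1+2(1+s)^2\big)+s^2(1+s).
\]
The last expression has the shape \eqref{eq:gformula}, with the polynomial of Example~\ref{ex:fano1} in its first term.
On the other hand, $g_M(s)/s=1-(1+s)+3(1+s)^2$.
So $g_M(s)/s$ need not lie in $\NN[1+s]$, and the terms of \eqref{eq:gformula} with $k\ge1$ cannot be dispensed with.
\end{example}

Our theorems concern the images of $y(M)$ and its twists on $\PP^{n-1}\times\PP^{n-1}$.
They leave open the analogous question on the Grassmannian itself.

\begin{question}
Do the coefficients of $y(M)$ in the basis of Schubert structure sheaves alternate in sign with the dimension, for every matroid $M$?
\end{question}

For complex realizable matroids this follows from a theorem of Brion \cite{Brion}; compare also \cite[Conjecture 9.13]{BF22}.
Larson and Stapledon \cite{LS} have proved that the coefficients of top dimension are nonnegative for all matroids,
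and Li \cite{Li} has done the same for flag matroids.

\end{document}
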